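# Null controllability of the heat equation on all planar Lipschitz domains, and a sharp criterion for rougher domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dirichlet heat equation on any bounded planar Lipschitz domain is null controllable, in any time and from any set of positive measure. More generally, this holds on every bounded finitely connected planar domain whose quasihyperbolic distance is integrable, such as the Koch snowflake. No weaker integrability condition suffices. On planar Lipschitz domains we also obtain the Lebeau–Robbiano spectral inequality, up to logarithmic factors in the exponent.

## 1. Introduction

Let Ω be a bounded domain and let L = −Δ be its Dirichlet Laplacian. For λ ≥ 1, let E_λ be the span of the eigenfunctions with eigenvalue at most λ². The heat equation is *null controllable from ω ⊂ Ω in time T* if, for every u₀ ∈ L²(Ω), there is g ∈ L²((0,T)×ω) such that the solution of

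$$\partial_tu+Lu=1_\omega g,\qquad u(0)=u_0,$$

satisfies u(T) = 0.

### Previous results

Null controllability was proved by Lebeau and Robbiano [LR] for smooth domains, and by Fursikov and Imanuvilov [FI] for C² domains. It follows from the spectral inequality

$$\|f\|_{L^2(\Omega)}\le e^{C\lambda}\|f\|_{L^2(\omega)},\qquad f\in E_\lambda. \tag{1.1}$$

Burq and Moyano [BM] treated W^{2,∞} manifolds with Lipschitz metrics.

For rough boundaries, the best result I know is due to Apraiz, Escauriaza, Wang and Zhang [AEWZ]. They proved (1.1) on Lipschitz domains that are also *locally star-shaped*. This class contains C¹ domains, convex domains, Lipschitz polyhedra, and domains with Lipschitz constant less than 1/2. The related doubling estimates in [LMNN1] and [ZZ] require a small Lipschitz constant or quasiconvexity.

For a general Lipschitz domain, (1.1) is taken as a hypothesis, both in [AEWZ] and in the 2026 paper [CLL]. To my knowledge, null controllability on general Lipschitz domains has been open in every dimension at least two. We settle it in the plane.

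### New results

Throughout, Ω ⊂ ℂ is a bounded domain whose complement in the Riemann sphere has finitely many components K₁,…,K_J, none of them a single point. Put d(X) = dist(X,∂Ω) and fix X₀ ∈ Ω. The quasihyperbolic distance is

$$k(X)=\inf\int\frac{|dY|}{d(Y)},$$

where the infimum is over curves in Ω from X₀ to X.

**Theorem 1.** *If k ∈ L¹(Ω), then the heat equation is null controllable in every time T > 0 from every measurable ω ⊂ Ω of positive measure. In particular, this holds on every bounded planar Lipschitz domain.*

Lipschitz domains, and more generally John domains, satisfy

$$k\le C\bigl(1+\log^+(1/d)\bigr). \tag{1.2}$$

Condition (1.2) implies that e^{ck} is integrable for some c > 0 [SS]. Theorem 1 therefore covers all bounded quasidiscs, including the Koch snowflake.

**Theorem 2.** *Assume k ∈ L¹(Ω) and |ω| > 0, and set*

$$M(\lambda)=\int_\Omega(1+k)\min\{\lambda/d,\ \lambda^4d^2\}\,dX. \tag{1.3}$$

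*Then, for all λ ≥ 1 and f ∈ E_λ,*

$$\|f\|_{L^2(\Omega)}\le \exp\Bigl(CM(\lambda)\log\bigl(2+M(\lambda)/\lambda\bigr)\Bigr)\|f\|_{L^2(\omega)}. \tag{1.4}$$

*If Ω is Lipschitz, one may take M(λ) = λ log(2λ) instead. In that case, for T ≤ 1, the control can be chosen with*

$$\|g\|_{L^2}\le\exp\bigl(CT^{-1}\log^2(2/T)\bigr)\|u_0\|_{L^2}.$$

**Theorem 3.** *Let Ψ: [0,∞) → [0,∞) be nondecreasing, with Ψ(t)/t → 0 as t → ∞. There is a bounded simply connected planar domain with Ψ(k) ∈ L¹(Ω) on which null controllability fails for every T > 0 and every ω ⋐ Ω.*

We do not treat higher dimensions. We also do not decide whether the logarithms in the Lipschitz case can be removed.

### Method

The starting point is the idea used by Wang, Xu and Zhang [WXZ, §3] for Logvinenko–Sereda sets under the Dirichlet condition. They lift f ∈ E_λ to a solution of an elliptic equation. They then discard a boundary layer of width ε/λ, which carries little of the mass of f, so that only interior balls of radius at least about 1/λ matter.

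Their observation set meets every wavelength ball, whereas ours is fixed. We must therefore discard the layer in the presence of an exponential weight. We do this in three steps.

1. We arrange the Taylor coefficients of the harmonic extension of f into a vector V with ΔV + BV = 0, where B is a constant, almost normal operator.
2. In conformal coordinates, we remove the potential in the boundary layer by dividing by an operator-valued solution close to the identity. Division by a scalar solution close to 1 is used in [LMNN2].
3. We build a subharmonic Carleman weight with one source for each Whitney square. Its size is O(M(λ)).

Conformal maps have been used for planar boundary unique continuation before; see [Vi].

## 2. Preliminaries

Constants C and implicit constants may depend on Ω, X₀ and ω. They never depend on λ or f, nor on the parameters Q, n and A below (until A is fixed in §4).

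In §§2–6, M = M(λ) denotes either (1.3) or, for a Lipschitz domain, λ log(2λ). In both cases

$$\lambda\lesssim M(\lambda)\lesssim\lambda^2,\qquad M(2\lambda)\le16M(\lambda),\qquad \sum_{j\ge0}4^{-j}M(2^j)<\infty. \tag{2.1}$$

To check this for (1.3), put Θ(t) = min(t,t⁴). The integrand is (1+k)Θ(λd)/d², and Σ_j Θ(2^j d)/(2^j d)² is bounded uniformly in d.

### Interior propagation of smallness

**Lemma 4.** *Let K ⊂ Ω be compact and let |ω| > 0. There are C and θ > 0 such that every f ∈ E_λ with ‖f‖_{L²(Ω)} ≤ 1 satisfies, for all α,*

$$\sup_K|\partial^\alpha f|\le C^{1+|\alpha|}\,\alpha!\,e^{\lambda}\|f\|_{L^2(\omega)}^\theta .$$

*Proof.* The function cosh(s√L)f is harmonic in Ω×(−1,1), with L² norm at most 2e^λ. Hence g = e^{−λ}f satisfies |∂^α g| ≤ C^{1+|α|}α! on each compact subset of Ω.

We use Vessella's theorem ([Ve]; see [AEWZ, Theorem 4]). If g obeys such bounds on a disc B_{2R}, and E ⊂ B_R has positive measure, then sup_{B_R}|g| ≤ C(∫_E|g|)^θ. Here C and θ > 0 depend only on those bounds, R and |E|.

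Apply this first with E ⊂ ω, and then along finite chains of overlapping discs. This gives |g| ≤ C‖f‖^θ_{L²(ω)} in a neighbourhood of K, with a smaller θ.

Finally, g extends holomorphically and boundedly to polydiscs of a fixed radius about points of K. The two-constants theorem in each variable gives the same smallness on smaller polydiscs, again with a smaller θ. Cauchy's estimates finish the proof. ∎

### Conformal collars

Let Z_i map the complement of K_i in the sphere conformally onto the unit disc. Fix a small h > 0 such that 2π/h is an integer, and put 𝕋 = ℝ/(2π/h)ℤ. For h small enough,

$$F_i(z)=Z_i^{-1}(e^{\mathrm{i}hz}),\qquad z=x+\mathrm{i}y,$$

maps 𝕋×(0,2) conformally into Ω. The complement in Ω of ⋃_i F_i({0<y<1/4}) is compact.

We work in one collar and drop the index i. On S = 𝕋×(0,1), set

$$\rho=|F'|^2,\qquad \delta=y|F'|.$$

Then

$$\delta\approx d\circ F,\qquad y|\nabla\log\delta|\le5,\qquad \Delta\log\delta=-y^{-2},\qquad \log(1/y)\lesssim1+k\circ F. \tag{2.2}$$

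Indeed, Koebe's theorems on the disc B(z,y) give d∘F ≥ δ/4 and y|F''/F'| ≤ 4. The Schwarz–Pick lemma on B(X,d(X)) gives |Z'| ≤ (1−|Z|²)/d. This yields d∘F ≲ δ and, after integration along curves, the last inequality. The identity in (2.2) holds because log|F'| is harmonic.

In particular, δ is bounded and tends to 0 uniformly as y → 0.

Fix ε = 1/(50J). Fix also a smooth nondecreasing χ with χ = 0 on (−∞,1] and χ = 1 on [2,∞). Split

$$\rho=\rho_0+\rho_1,\qquad \rho_1=\chi(\lambda\delta/\varepsilon)\rho .$$

Thus ρ₀ is supported in the boundary layer λδ ≤ 2ε.

Cover {0 < y ≤ 1/2} by the Whitney squares Q = [aℓ,(a+1)ℓ]×[ℓ,2ℓ], with a ∈ ℤ and ℓ = ℓ_Q ∈ {1/4, 1/8, …}. We use the following notation:

- x_Q is the abscissa of the centre of Q;
- δ_Q is the value of δ at the centre;
- Q\* is the concentric open square of side 3ℓ/2.

The squares Q\* have bounded overlap, and δ ≈ δ_Q on Q\*. Call Q *thick* if Q\* meets {λδ ≥ ε}. There are finitely many thick squares.

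## 3. A Carleman estimate

Let H be a complex Hilbert space. For a weight Φ and an H-valued function u, write

$$\mathcal N(u)=\int \Delta\Phi\;e^{2\Phi}|\nabla u|^2 .$$

Call u *admissible* if it is smooth on the closure of S and vanishes for y = 0 and for y ≥ 1/2.

### Two basic inequalities

The first is the Carleman–Hörmander inequality with a boundary term.

**Lemma 5.** *If Φ is real and smooth on the closure of S, with Φ_y ≥ 0 on y = 0, then every admissible u satisfies*

$$2\mathcal N(u)\le\int_Se^{2\Phi}|\Delta u|^2.$$

*Proof.* By taking components, we may assume that u is real and scalar. Put

$$g=e^\Phi(u_x-iu_y),\qquad D_1=\partial_x-i\Phi_y,\qquad D_2=\partial_y+i\Phi_x.$$

Then (D₁+iD₂)g = e^ΦΔu and [D₁,D₂] = iΔΦ. Consequently,

$$|(D_1+iD_2)g|^2-|(D_1-iD_2)g|^2=2\Delta\Phi|g|^2+2\partial_x\operatorname{Im}(g\overline{D_2g})-2\partial_y\operatorname{Im}(g\overline{D_1g}).$$

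On y = 0 the function g is purely imaginary, so $\operatorname{Im}(g\overline{D_1g})=\Phi_y|g|^2\ge0$ there. Integration over S proves the lemma. ∎

**Lemma 6.** *Let U be an open square of side 3/2. Let Φ ∈ C⁴(U) be real, and suppose that for some τ, μ > 0,*

$$|\nabla\Phi|\ge\tau,\qquad |\nabla^j\Phi|\le C_0\tau\quad(1\le j\le4),\qquad \mu\le\Delta\Phi\le C_0\mu .$$

*Let r be real, with |r| + |∇r| ≤ C₀. Let T be a bounded operator on H, and put*

$$\kappa=1+\|T\|/\tau+\|[T^*,T]\|/\tau^2.$$

*There is C₁, depending only on C₀, such that if μ ≥ C₁κ, then*

$$\mathcal N(u)\le C_1\int e^{2\Phi}|\Delta u+rTu|^2\qquad\text{for all }u\in C_c^\infty(U;H).$$

*Proof.* We have μ ≲ τ. Taking C₁ large, we may therefore assume τ ≥ 1 and ‖T‖ ≤ τ².

Write T = T₁ + iT₂ with T₁ and T₂ self-adjoint, and put w = e^Φu. Then e^Φ(Δ+rT)u = P₊w + P₋w, where

$$P_+=\Delta+|\nabla\Phi|^2+rT_1,\qquad P_-=-2\nabla\Phi\cdot\nabla-\Delta\Phi+irT_2 .$$

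The operator P₊ is symmetric and P₋ is antisymmetric. With L² norms, set

$$R^2=\|P_+w\|^2+\|P_-w\|^2,\qquad N^2=\|\nabla w\|^2+\tau^2\|w\|^2.$$

Integration by parts gives

$$2\operatorname{Re}\langle P_+w,P_-w\rangle=4\int\Bigl(\Phi''(\nabla w,\nabla w)+\Phi''(\nabla\Phi,\nabla\Phi)|w|^2\Bigr)+O(\kappa N^2). \tag{3.1}$$

The error consists of the following four terms, each of which is O(κN²):

$$-\int\Delta^2\Phi\,|w|^2,\qquad -2\operatorname{Re}\int\langle\nabla r\cdot\nabla w,iT_2w\rangle,$$

$$2\int\nabla\Phi\cdot\nabla r\,\langle T_1w,w\rangle,\qquad \int r^2\langle i[T_1,T_2]w,w\rangle .$$

Let e = ∇Φ/|∇Φ| and a = Φ''(e^⊥,e^⊥), so that |a| + |∇a| ≲ τ. In two dimensions, Φ''(e,e) = ΔΦ − a. The integrand in (3.1) therefore equals

$$\Delta\Phi|\nabla\Phi|^2|w|^2+a\bigl(|\nabla w|^2-|\nabla\Phi|^2|w|^2\bigr)+O\bigl(\tau|\partial_ew||\nabla w|\bigr).$$

The definition of P₋ gives τ‖∂_e w‖ ≲ R + κN. Moreover,

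$$\int a\bigl(|\nabla w|^2-|\nabla\Phi|^2|w|^2\bigr)=-\operatorname{Re}\int\bigl\langle a(P_+-rT_1)w+\nabla a\cdot\nabla w,\,w\bigr\rangle=O(RN+\kappa N^2).$$

It follows that

$$\|P_+w+P_-w\|^2\ge\tfrac12R^2+4\mu\tau^2\|w\|^2-C\kappa N^2 .$$

Pairing P₊w with w gives N² ≲ τ²‖w‖² + τ^{−2}R². Hence μN² ≲ μτ²‖w‖² + R². For C₁ large we conclude that μN² ≲ ‖P₊w + P₋w‖². Finally, 𝒩(u) ≲ μN². ∎

### The weight

For a Whitney square Q of side ℓ, define

$$g_Q(z)=\frac2h\sin\frac{h(z-x_Q+i\ell)}2,\qquad \varphi_Q=\log\bigl(\ell^2+|g_Q|^2\bigr),\qquad r_Q=|x-x_Q|+y+\ell .$$

Distances are taken on the cylinder. Since

$$|g_Q|^2=2h^{-2}\bigl(\cosh h(y+\ell)-\cos h(x-x_Q)\bigr)\approx r_Q^2,$$

the function φ_Q is well defined and smooth on the closure of S. Direct differentiation gives

$$\partial_y\varphi_Q\approx\frac{y+\ell}{r_Q^2},\qquad |\nabla^j\varphi_Q|\lesssim r_Q^{-j}\ \ (1\le j\le4),\qquad \Delta\varphi_Q=\frac{4\ell^2|g_Q'|^2}{(\ell^2+|g_Q|^2)^2},$$

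where |g_Q'|² = cos²(h(x−x_Q)/2) + sinh²(h(y+ℓ)/2). We record three consequences.

**(a)** Each of ∂_yφ_Q and Δφ_Q is positive, and varies by at most a fixed factor on any enlarged Whitney square. This holds because r_Q, y+ℓ and |g_Q'| are uniformly Lipschitz and are all ≳ y.

**(b)** For 2 ≤ j ≤ 4, we have y^j|∇^jφ_Q| ≲ y²/r_Q² ≲ y∂_yφ_Q.

**(c)** If |x−x_Q| ≤ ℓ and y ≥ 3ℓ/4, then ∂_yφ_Q ≳ 1/y and Δφ_Q ≳ ℓ²/y⁴.

**Proposition 7.** *Let B be an operator on H with*

$$\|B\|\le2\lambda^2,\qquad\|[B^*,B]\|\le4\lambda^3. \tag{3.2}$$

*Let the numbers m_Q ≥ 0 satisfy sup_S Σ_Q m_Q(1+|φ_Q|) < ∞, and suppose that m_Q ≥ A(1+λδ_Q) for thick Q. Put Φ = Σ_Q m_Qφ_Q. If A exceeds a constant depending only on Ω, then every admissible u satisfies*

$$\mathcal N(u)+\sum_{Q\ \mathrm{thick}}\ell_Q^{-4}\int_{Q^*}e^{2\Phi}|u|^2\lesssim\int_Se^{2\Phi}|\Delta u+\rho_1Bu|^2 .$$

*Proof.* The series for Φ converges in C⁴ on compact subsets of S, and its partial sums are uniformly bounded. Apply Lemma 5 to the partial sums. By Fatou's lemma and dominated convergence, its conclusion holds for Φ. In particular, 𝒩(u) < ∞.

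*Step 1: thick squares.* Let Q be thick, and put

$$\tau=\ell\inf_{Q^*}|\nabla\Phi|,\qquad\mu=\ell^2\inf_{Q^*}\Delta\Phi.$$

By (a) and (b), on Q\* we have ℓ²ΔΦ ≈ μ and ℓ^j|∇^jΦ| ≲ τ for 2 ≤ j ≤ 4. The case j = 2 also gives ℓ|∇Φ| ≲ τ. By (c), both τ and μ are ≳ A(1+λδ_Q).

Rescale Q\* by 1/ℓ, and take r = ℓ²ρ₁/δ_Q² and T = δ_Q²B. The required bound on r follows from (2.2). By (3.2) and the boundedness of δ,

$$\kappa\lesssim1+(\lambda\delta_Q)^2/\tau+(\lambda\delta_Q)^3/\tau^2\lesssim1+\lambda\delta_Q\lesssim\mu/A .$$

Thus, for large A, Lemma 6 applies to functions compactly supported in Q\*.

*Step 2: a Hardy inequality.* Let Q be thick and (x,y) ∈ Q\*. For large A, (c) gives Φ_y(x,t) ≥ 3/t for t ≥ y. Hence

$$(e^\Phi|u|)(x,y)\le\int_y^1(y/t)^3\,(e^\Phi|\nabla u|)(x,t)\,dt .$$

By Cauchy–Schwarz, the square of the right side is at most Cℓ∫_y^1(ℓ/t)⁴e^{2Φ}|∇u|²dt. Integrating over Q\* and using (c), we obtain

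$$\int_{Q^*}e^{2\Phi}\bigl(\ell^{-4}|u|^2+\ell^{-2}|\nabla u|^2\bigr)\lesssim\int_S\Delta\varphi_Q\,e^{2\Phi}|\nabla u|^2 .$$

Let ℰ be the sum of the left sides over all thick Q. Since m_Q ≥ A for these squares, ℰ ≲ 𝒩(u)/A.

*Step 3: gluing.* Choose ξ_Q ∈ C_c^∞(Q\*) with |∇^jξ_Q| ≲ ℓ_Q^{−j} for j ≤ 2, and with Σξ_Q = 1 on {0 < y ≤ 1/2}. Put ξ₀ = 1 − Σ_{Q thick}ξ_Q. Then ρ₁ξ₀u = 0.

Apply Lemma 5 to ξ₀u, and Step 1 to ξ_Qu for each thick Q. All derivatives of these cutoffs are supported in the enlarged thick squares. Bounded overlap gives

$$\mathcal N(u)\lesssim\int_Se^{2\Phi}|\Delta u+\rho_1Bu|^2+\mathcal E .$$

For large A, Step 2 lets us absorb ℰ. It also bounds the remaining term in the statement. ∎

## 4. Removing the boundary layer

**Proposition 8.** *Let B satisfy (3.2). Let v: S → H be smooth and bounded, tend to 0 uniformly as y → 0, and solve Δv + ρBv = 0. Then*

$$\int_{\{y\le1/4,\ \lambda\delta\ge\varepsilon\}}|v|^2\rho\ \le\ e^{CM}\sup_{1/4\le y\le3/8}\bigl(|v|+|\nabla v|\bigr)^2 .$$

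*Proof.* Let 𝒢 be the Dirichlet Green operator of −Δ on S.

*Step 1: a barrier.* Put γ = 1/50. By (2.2),

$$-\Delta\delta^\gamma=\gamma\delta^\gamma\bigl(y^{-2}-\gamma|\nabla\log\delta|^2\bigr)\ge\tfrac1{100}\delta^{\gamma-2}\rho .$$

For η > 0, the function min(δ,η)^γ is therefore positive and superharmonic. It dominates the Green potential of its Riesz measure, so

$$\mathcal G\bigl(\rho1_{\{\delta<\eta\}}\bigr)\le100\,\eta^{2-\gamma}\min(\delta,\eta)^\gamma\le100\eta^2. \tag{4.1}$$

Set p = λ²𝒢ρ₀. Taking η = 2ε/λ shows that 0 ≤ p ≤ 400ε² ≤ 1/6, and that p → 0 uniformly as y → 0.

*Step 2: a solution close to the identity.* To avoid questions of regularity at y = 0, we truncate, setting ρ_{0,n} = χ(ny)ρ₀. The map w ↦ 𝒢(ρ_{0,n}Bw) has norm at most 1/3 on bounded functions. So the equation

$$G_n=I+\mathcal G(\rho_{0,n}BG_n)$$

has an operator-valued solution, given by a Neumann series. It commutes with B, and

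$$\Delta G_n+\rho_{0,n}BG_n=0,\qquad\|G_n-I\|\le3p\le\tfrac12 .$$

Near y = 0, the function G_n − I is harmonic with zero boundary values. By reflection it is smooth up to y = 0. The interior gradient estimate, applied to its matrix coefficients, gives

$$\ell_Q\sup_Q\|\nabla G_n\|\lesssim\beta_Q:=\ell_Q^{-1}\|p\|_{L^2(Q^*)}+\ell_Q^2\lambda^2\sup_{Q^*}\rho_0 . \tag{4.2}$$

Note that β_Q ≲ 1. Define

$$m_Q=A\bigl(\beta_Q^2+(1+\lambda\delta_Q)1_{\{Q\text{ thick}\}}\bigr),\qquad\Phi=\sum_Qm_Q\varphi_Q .$$

These do not depend on n.

*Step 3: the size of the weight.* We claim that

$$\sup_{z\in S}\sum_Qm_Q\bigl(1+|\varphi_Q(z)|\bigr)\lesssim AM. \tag{4.3}$$

Fix z ∈ S. In this step the variable of integration is w = x + iy. Put

$$\sigma(w)=C_*-\log(|z-w|+y),$$

with C_\* chosen independently of z so that σ ≥ 4. Then 1 + |φ_Q(z)| ≲ σ on Q\*. Also y|∇σ| ≤ 2, so |∇√σ|² ≤ σ/(16y²).

Let p_n = λ²𝒢ρ_{0,n}. Hardy's inequality and integration by parts give

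$$\frac14\int\frac{\sigma p_n^2}{y^2}\le\int|\nabla(\sqrt\sigma\,p_n)|^2=\int\sigma p_n\lambda^2\rho_{0,n}+\int|\nabla\sqrt\sigma|^2p_n^2 .$$

Absorb the last term, apply Cauchy–Schwarz, and let p_n increase to p. We obtain

$$\int\frac{\sigma p^2}{y^2}\lesssim\int\sigma y^2\lambda^4\rho_0^2\le\mathcal I:=\int_S\frac{\sigma\,\Theta(\lambda\delta)}{y^2}.$$

This controls the contribution of the first term of β_Q.

The square of the second term of β_Q is ≲ Θ(λδ) on Q\*, since that term vanishes unless λδ_Q ≲ 1. For thick Q, we also have 1 + λδ_Q ≲ Θ(λδ) on Q\*. Therefore the sum in (4.3) is ≲ A𝓘.

Now change variables to Y = F(w). By (2.2), dx dy/y² ≈ dY/d(Y)², and σ(w) ≲ 1 + log(1/y) ≲ 1 + k(Y). This proves (4.3) with M given by (1.3).

Suppose next that Ω is Lipschitz. By (1.2) and (2.2), δ ≲ y^α for some α ∈ (0,1). Thus |F'| ≲ y^{α−1}, and F is α-Hölder on S. With X = F(z), it follows that

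$$\sigma(w)\lesssim1+\log^+(1/|X-Y|).$$

A Lipschitz domain satisfies |{d<s} ∩ B(X,t)| ≲ st for all s, t > 0. Hence

$$\int_{\{d<s\}}\Bigl(1+\log^+\frac1{|X-Y|}\Bigr)dY\lesssim s .$$

Summing over dyadic s ≲ 1 gives 𝓘 ≲ Σ_s Θ(λs)/s ≲ λ log(2λ). So (4.3) holds in this case too.

*Step 4: approximating v.* Let e_n be the bounded solution of

$$e_n=\mathcal G\bigl((\rho_0-\rho_{0,n})Bv\bigr)+\mathcal G(\rho_{0,n}Be_n).$$

Here λ and v are fixed. The supremum of δ on the support of ρ₀ − ρ_{0,n} tends to 0, so (4.1) gives e_n → 0 uniformly. By interior estimates, ∇e_n → 0 locally uniformly. Moreover, |e_n| is bounded by a multiple of p, so e_n vanishes at y = 0.

The function v_n = v − e_n satisfies

$$\Delta v_n+(\rho_{0,n}+\rho_1)Bv_n=-\rho_1Be_n .$$

It is harmonic near y = 0 and vanishes on y = 0, so it is smooth up to that line.

*Step 5: applying the Carleman estimate.* Put w_n = G_n^{−1}v_n. Since G_n commutes with B,

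$$\Delta w_n+\rho_1Bw_n=-2G_n^{-1}\nabla G_n\cdot\nabla w_n-G_n^{-1}\rho_1Be_n .$$

Let ψ(y) be smooth, equal to 1 for y ≤ 1/4 and to 0 for y ≥ 3/8. Then u = ψw_n is admissible, and

$$\Delta u+\rho_1Bu=-2G_n^{-1}\nabla G_n\cdot\nabla u+R_n,$$

where

$$R_n=2\psi'\partial_yw_n+\psi''w_n+2\psi'G_n^{-1}(\partial_yG_n)w_n-\psi G_n^{-1}\rho_1Be_n .$$

For fixed λ, the function ρ₁ is bounded. By (4.2) and Step 4,

$$\limsup_{n\to\infty}\|R_n\|_{L^2(S)}\lesssim\sup_{1/4\le y\le3/8}(|v|+|\nabla v|).$$

By (4.2) and (c), ‖∇G_n‖² ≲ ΔΦ/A on the support of u. The first-order term therefore contributes at most C𝒩(u)/A to the right side of Proposition 7. Fix A large enough to absorb it. Using (4.3), we get

$$\sum_{Q\text{ thick}}\ell_Q^{-4}\int_{Q^*}|u|^2\le e^{CM}\|R_n\|_{L^2(S)}^2 .$$

The thick squares cover {y ≤ 1/4, λδ ≥ ε}. On this set |v_n| ≤ (3/2)|u|, and on each Q we have ρ ≲ ℓ_Q^{−2}. Letting n → ∞ proves the proposition. ∎

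## 5. The main estimate

**Proposition 9.** *Let |ω| > 0. There is C₂ ≥ 1 such that every f ∈ E_λ with ‖f‖_{L²(Ω)} = 1 satisfies*

$$\max_{0\le j\le C_2M}\|f_j\|_{L^2(\omega)}\ge e^{-C_2M},\qquad\text{where } f_j=\lambda^{-2j}L^jf .$$

*Proof.* On H = ℓ²({0,1,2,…}), define the weighted shift

$$(B\xi)_j=b_j\xi_{j+1},\qquad b_j=2\lambda^2\min\{1,(j+1)/\lambda\}^{1/2}.$$

Its commutator [B\*,B] is diagonal, with entries b_{j−1}² − b_j², where b_{−1} = 0. So B satisfies (3.2).

Define V = (V_j) by V₀ = f and V_j = L^jf/(b₀⋯b_{j−1}). Since ∏_{i=1}^j max(1,λ/i) ≤ e^λ, we have

$$V_j=a_jf_j,\qquad 0<a_j\le2^{-j}e^{\lambda/2}. \tag{5.1}$$

By construction, ΔV + BV = 0.

The function V is a finite sum of Dirichlet eigenfunctions with coefficients in H. Every boundary point lies in a nondegenerate continuum of the complement, and so is regular for the Dirichlet problem. Hence V is continuous on the closure of Ω and vanishes on ∂Ω. Proposition 8 therefore applies to v = V∘F in each collar.

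The boundary layer carries little mass, as in [WXZ, §3.2]. Indeed, Hardy's inequality in y and the conformal invariance of the Dirichlet integral give

$$\int_{\{\lambda\delta<\varepsilon\}}|f\circ F|^2\rho\le\frac{\varepsilon^2}{\lambda^2}\int_S\frac{|f\circ F|^2}{y^2}\le\frac{4\varepsilon^2}{\lambda^2}\|\nabla f\|^2_{L^2(\Omega)}\le4\varepsilon^2 .$$

The J layers together thus carry at most half of ∫|f|². Proposition 8 controls the rest of each set F_i({y ≤ 1/4}), and what remains of Ω lies in a fixed compact set. Hence, for a compact K ⊂ Ω independent of λ,

$$1\le e^{CM}\sup_K(|V|+|\nabla V|).$$

Each f_j lies in E_λ and has norm at most 1. By (5.1), Lemma 4 and λ ≲ M,

$$1\le e^{CM}\sum_{j\ge0}2^{-j}\|f_j\|_{L^2(\omega)}^\theta .$$

For C₂ large, the terms with j > C₂M contribute at most 1/2 to the right side. Enlarging C₂ once more proves the proposition. ∎

## 6. Proofs of Theorems 1 and 2

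### The spectral inequality

Let f ∈ E_λ have norm 1, and fix a disc D ⋐ Ω. Apply Proposition 9 with D in place of ω. For j ≤ C₂M, Lemma 4 gives

$$\|f_j\|_{L^2(D)}\le C^{1+j}\lambda^{-2j}(2j)!\,e^\lambda\|f\|_{L^2(\omega)}^\theta\le e^{CM\log(2+M/\lambda)}\|f\|_{L^2(\omega)}^\theta .$$

Together, these prove (1.4).

### Observing low frequencies

Put t_λ = M/λ². We claim that

$$\|f\|_{L^2(\Omega)}\le e^{CM}\|e^{-tL}f\|_{L^2((0,t_\lambda)\times\omega)},\qquad f\in E_\lambda. \tag{6.1}$$

Normalize ‖f‖_{L²(Ω)} = 1. Let η be the norm of s ↦ exp(−s t_λL)f in L²((0,1)×ω). On [0,1], this function differs from its Taylor polynomial

$$\sum_{j<n}\frac{(-sM)^j}{j!}f_j$$

by at most Mⁿ/n! in L²(Ω).

The coefficients of a Hilbert-valued polynomial of degree less than n are at most C₃ⁿ times its L²(0,1) norm, with C₃ absolute. This follows by expanding in Legendre polynomials. Hence

$$\|f_j\|_{L^2(\omega)}\le j!\,M^{-j}C_3^n\bigl(\eta+M^n/n!\bigr),\qquad j<n .$$

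For j ≤ C₂M we have j!M^{−j} ≤ C₂^{C₂M}. Take n = ⌈bM⌉ with b > C₂. Proposition 9 gives

$$e^{-C_4M}\le C_3^n\eta+(eC_3/b)^n,$$

with C₄ independent of b. For a sufficiently large fixed b, the last term is at most half of the left side. Thus η ≥ e^{−CM}. Since t_λ ≳ 1/λ, this proves (6.1).

### Constructing the control

We use the iteration of Lebeau and Robbiano [LR]. By duality, (6.1) has the following consequence. Any state U can be steered in time t_λ to a state orthogonal to E_λ, with both the control and the new state of norm at most e^{C₅M}‖U‖.

Let λ_j = 2^j and M_j = M(λ_j), and put b = 17C₅ + 1. By (2.1), we can choose j₀ such that

$$(1+b)\sum_{j\ge j_0}4^{-j}M_j\le T .$$

Start with U_{j₀} = u₀. At stage j, steer U_j as above with λ = λ_j. Then let the solution evolve freely for time b·4^{−j}M_j, and call the result U_{j+1}. The free evolution multiplies the norm by at most e^{−bM_j}, so

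$$\|U_{j+1}\|\le e^{-(16C_5+1)M_j}\|U_j\| .$$

Since M_{j+1} ≤ 16M_j, the control used at stage j+1 has norm at most e^{−M_j}‖u₀‖. The concatenated control therefore has L² norm at most exp(CM_{j₀})‖u₀‖.

The states U_j tend to zero. By continuity, the solution vanishes at the limiting time, which is at most T, and we use the zero control afterwards. This proves Theorem 1.

If Ω is Lipschitz and T ≤ 1, then M(λ) = λ log(2λ), and we may choose 2^{j₀} ≲ T^{−1}log(2/T). This gives M_{j₀} ≲ T^{−1}log²(2/T) and completes the proof of Theorem 2. ∎

## 7. Proof of Theorem 3

We use a domain of the classical rooms-and-passages type. For j ≥ 1, let r_j ≤ 2^{−j−3} be positive numbers to be chosen, and put

$$c_j=2^{-j},\qquad D_j=jr_j^{-2},\qquad w_j=r_j/D_j.$$

To the square Ω₀ = (0,1)×(−1,0), attach the passages and rooms

$$P_j=\{|x_1-c_j|<w_j/2,\ 0\le x_2\le r_j\},\qquad R_j=\{|x_1-c_j|<r_j/2,\ r_j<x_2<2r_j\}.$$

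The union Ω is a bounded simply connected domain. Let X₀ be the centre of Ω₀.

*Integrability.* In a square of side r, the quasihyperbolic distance from the centre to a point at distance s from the boundary is at most C(1 + log(r/s)). Its mean over the square is thus bounded by an absolute constant. In particular, k ∈ L¹(Ω₀).

To reach the centre of R_j from X₀, go first to (c_j,−w_j) and then vertically upward. The cost is ≲ log(1/w_j) + D_j ≲ D_j. Moving from this path to the other points of P_j or R_j adds a cost of bounded mean. Hence, with an absolute constant,

$$\int_{P_j\cup R_j}k\le Cr_j^2D_j=Cj .$$

Choose A_j such that Ψ(t) ≤ 2^{−j}t/j + A_j for all t. Then choose r_j so small that A_jr_j² ≤ 2^{−j}. The integral of Ψ(k) over P_j ∪ R_j is now O(2^{−j}), so Ψ(k) ∈ L¹(Ω).

*Failure of observability.* Let u₀ be the positive first Dirichlet eigenfunction of R_j, with maximum 1, extended by zero. Put u = e^{−tL}u₀. By domain monotonicity of the heat kernel,

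$$e^{-2\pi^2t/r_j^2}u_0\le u\le1,\qquad\text{so}\qquad\|u(T)\|_{L^2(\Omega)}^2\ge\tfrac14r_j^2e^{-4\pi^2T/r_j^2}.$$

The function v = ∫₀^∞ u dt = L^{−1}u₀ is bounded independently of j. It vanishes on ∂Ω and is harmonic outside the closure of R_j. In P_j, the maximum principle gives

$$v\le C\cos\Bigl(\frac{x_1-c_j}{w_j}\Bigr)\frac{\cosh((x_2-r_j/2)/w_j)}{\cosh(D_j/2)} .$$

Thus v ≤ Ce^{−D_j/2} on the middle cross-section of P_j. By the maximum principle again, the same bound holds on all of Ω outside P_j ∪ R_j.

A fixed ω ⋐ Ω is disjoint from P_j ∪ R_j for large j. For such j,

$$\int_0^T\!\!\int_\omega u^2\le\int_\omega v\le Ce^{-j/(2r_j^2)} .$$

For each fixed T, the ratio of this quantity to ‖u(T)‖² tends to 0 as j → ∞. So the observability inequality

$$\|u(T)\|_{L^2(\Omega)}^2\le C\int_0^T\!\!\int_\omega u^2$$

fails. This inequality is equivalent to null controllability by duality. ∎
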